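\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\newtheorem{example}[definition]{Example}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\title[Exponential mixing on every surface]{Every closed surface carries an exponentially mixing conservative diffeomorphism}
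\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that every closed connected surface, including the sphere, carries an area preserving $C^{1+\alpha}$ diffeomorphism that is isotopic to the identity and exponentially mixing of all orders. On the two-torus we obtain an exponentially mixing, time periodic, divergence free velocity field of class $C^{1+\alpha}$. The maps depend on one random parameter, which is sampled once and then frozen. An annealed estimate shows that, for most values of the parameter, no orbit returns too often to the places where the map folds.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Random and deterministic mixing}

Let $M$ be a closed connected surface with a smooth area $\vol$ of total mass one. When a new element of $\Diff_{\vol}(M)$ is drawn independently at every step, exponential mixing is well understood. DeWitt and Dolgopyat proved it for expanding on average systems on surfaces \cite{DD24}. In \cite{DD25} they showed that an annealed estimate for the two-point motion suffices to make almost every realization mix exponentially. The topology of $M$ plays no role in these theorems. For a single diffeomorphism, on the other hand, even existence has been unclear. Conservative Anosov diffeomorphisms mix exponentially, but the only surface that carries them is the torus, and they are never isotopic to the identity.

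The aim of this paper is to show that fresh randomness is not needed. Our main result, Theorem \ref{ThMain}, gives an exponentially mixing conservative diffeomorphism on every $M$. To our knowledge, no example of class $C^1$ was known on the sphere, or in the isotopy class of the identity on any closed surface.

The question belongs to the smooth realization problem. Katok \cite{Ka} constructed Bernoulli diffeomorphisms on all surfaces. Whether exponential decay of correlations can be realized on a given manifold is asked by Pesin, Senti and Shahidi \cite{PSS}, and is attributed to Dolgopyat and Pesin in \cite{Ou}. The paper \cite{PSS} obtains $C^{1+\alpha}$ examples with polynomial decay on every oriented surface. The same question arises for incompressible flows. Smooth random flows on $\T^2$ can mix exponentially \cite{BCZG}, and so can a smooth autonomous flow on $\T^3$ \cite{JZ}. The time periodic examples on $\T^2$, due to Myers Hill, Sturman and Wilson \cite{MSW} and to Elgindi, Liss and Mattingly \cite{ELM}, are piecewise linear and only Lipschitz. They are the closest predecessors of our maps. In another direction, Dolgopyat, Fayad and Okunev \cite{DFO} iterate one long random word periodically and obtain small correlations for an exponentially long, but finite, time. Positive entropy is known for important maps isotopic to the identity, see \cite{BT,Sl} and the references there, but it does not give ergodicity.

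One might hope simply to round the corners of a piecewise linear example. The trouble is that the derivative then passes through values that send the unstable direction to the stable one. Such folds are the source of the elliptic islands of the standard map \cite{Du}. We deal with them in two steps. First, we round each corner so that the derivative is a devil's staircase. Almost every orbit then sees only countably many matrices, and these can be chosen so that a product is hyperbolic provided that it does not use the small steps of the staircase too often. Second, we show that for most parameters \emph{no} orbit uses the small steps too often. Since the parameter is frozen, successive returns to the folds are far from independent. We bound the total weight of all chains of returns by powers of one Hilbert--Schmidt norm. The expected square of this norm involves a single return, so no independence is needed.

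Several ingredients have a long history. The maps are linked twist maps \cite{BE}. Inductive exclusion of parameters goes back to Jakobson \cite{Ja} and Benedicks and Carleson \cite{BC}, and was applied to matrix products by Young \cite{Y97}. The last two sections adapt the method of growth lemmas and coupling \cite{Y99,CD}.

\subsection{Definitions}

\begin{definition}\label{DefEM}
A map $f\in\Diff^1_{\vol}(M)$ is \emph{exponentially mixing of all orders} if for every $k\ge1$ and $s\in(0,1]$ there are $C,\gamma>0$ such that, for all $s$-H\"older functions $A_0,\dots,A_k$ and all $n_0<\dots<n_k$,
\[
\left|\int\prod_{i=0}^k A_i\circ f^{n_i}\,d\vol-\prod_{i=0}^k\int A_i\,d\vol\right|
\le Ce^{-\gamma\min_i(n_{i+1}-n_i)}\prod_{i=0}^k\|A_i\|_{C^s}.
\]
If this holds for $k=1$, then $f$ is \emph{exponentially mixing}.
\end{definition}

By interpolation, exponential mixing may equally be stated in any Sobolev space of positive index \cite[Sec.~5]{DD25}.

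\begin{definition}
A divergence free velocity field with flow maps $\Phi_t$ is an \emph{exponential mixer} if there are $C,\gamma>0$ such that, for all Lipschitz $A,B$ of zero mean and all $t\ge0$,
\[
\left|\int A\,(B\circ\Phi_t)\,d\vol\right|\le Ce^{-\gamma t}\|A\|_{\rm Lip}\|B\|_{\rm Lip}.
\]
\end{definition}

\subsection{Statements of main results}

\begin{theorem}\label{ThMain}
Let $M$ be a closed connected surface, orientable or not, with a smooth area. There exist $\alpha>0$ and $f\in\Diff^{1+\alpha}_{\vol}(M)$, isotopic to the identity, such that $f$ is exponentially mixing of all orders.

Moreover, for every $\eps>0$ there is a $C^1$ continuous family $(f_a)_{a\in[0,1]}$ in $\Diff^{1+\alpha}_{\vol}(M)$ such that $f_a$ has these properties for a set of $a$ of measure at least $1-\eps$.
\end{theorem}

\begin{theorem}\label{ThFlow}
For some $\alpha>0$ there is an exponential mixer on the flat torus $\T^2$ that is periodic and smooth in time and of class $C^{1+\alpha}$ in space. At each time it is a shear flow.
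\end{theorem}

Exponentially mixing conservative $C^{1+\alpha}$ diffeomorphisms are Bernoulli \cite[Thm.~1.1]{DKRH}, and exponential mixing of all orders implies the central limit theorem \cite{BG}. Hence:

\begin{corollary}
The maps of Theorem \ref{ThMain} are Bernoulli. For every H\"older $A$ of zero mean, $N^{-1/2}\sum_{n<N}A\circ f^n$ converges in law to the centered normal distribution with variance $\sum_{n\in\mathbb Z}\int A\,(A\circ f^n)\,d\vol$.
\end{corollary}

\begin{remark}
The exponent $\alpha$ given by the proof is small. The staircase is essential to the method, and we do not know whether the theorems hold in class $C^2$.
\end{remark}

\subsection{Structure of the paper}
Section \ref{SecObs} explains why two simpler constructions fail. Section \ref{SecPre} fixes conventions and introduces the staircase. The maps are built in Section \ref{SecCon}. In Section \ref{SecHyp} we choose the heights of the steps so that all sparse words are hyperbolic, and in Section \ref{SecSparse} we show that for most parameters all itineraries are sparse. Section \ref{SecSeg} studies the images of unstable segments. The theorems are proved in Section \ref{SecMix}.

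\section{Obstructions}\label{SecObs}

Exponential mixing constrains every periodic orbit. The following argument is a special case of one used in \cite{DKRH}.

\begin{proposition}\label{PrObs}
If $f\in\Diff^1_{\vol}(M)$ is exponentially mixing, then all of its periodic points are hyperbolic.
\end{proposition}

\begin{proof}
Let $p$ be a nonhyperbolic fixed point of $g=f^q$. Both eigenvalues have modulus one. Fix $B\ge0$ of mean one that vanishes near $p$. Given $\eps>0$, the map $g$ is $e^\eps$-Lipschitz near $p$ in a suitable norm. So $B\circ g^n$ vanishes on a ball of radius $ce^{-\eps n}$ about $p$. A bump function on this ball has Lipschitz norm $O(e^{\eps n})$, and its correlation with $B\circ g^n$ has size at least $c'e^{-2\eps n}$. For small $\eps$ this contradicts exponential mixing.
\end{proof}

\begin{example} (Slowing down)
The maps of \cite{Ka,PSS} come from an Anosov map that is slowed down until some fixed points become neutral. The resulting maps have nonhyperbolic fixed points, so they cannot mix exponentially.
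\end{example}

\begin{example} (Rounding corners)
Let $V\colon\T\to\T$ be piecewise linear with slopes $\pm L$, where $L>2$ and both signs occur. The map $(x,y)\mapsto(V(x)+a-y,\,x)$ preserves a cone field for every $a$. If $V$ is made $C^1$, then $|V'(x_0)|<2$ at some point $x_0$. For $a=2x_0-V(x_0)$ the point $(x_0,x_0)$ is fixed and elliptic. Thus parameters have to be excluded, however the corners are rounded.
\end{example}

\section{Preliminaries}\label{SecPre}

\subsection{Conventions}
The construction depends on finitely many geometric choices, made in Section \ref{SecCon}, and on five large integers, chosen in the order
\[
\Gamma,\quad L,\quad P,\quad \Omega,\quad h_1 .
\]
Each is sufficiently large in terms of the geometry and of its predecessors. Constants $C,c>0$ depend only on the geometry and on $\Gamma$. Constants $C_L$ may also depend on $L$. Constants $C_*,c_*$ may depend on the whole construction, but not on the parameter $a$. Put $h_0=0$, $h_k=200^{k-1}h_1$ for $k\geq 1$, and
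\[
Q_k=2^{h_k},\qquad q_k=Q_k/Q_{k-1},\qquad \theta_k=Q_k^{-\Gamma},\qquad \delta_k=Q_k^{-\Omega}.
\]
Angles between lines are always measured by their sines. We use two classical facts.

\begin{lemma}[Remez \cite{Re}]\label{LmRemez}
If $p$ is a real polynomial of degree at most $d$ and $S\subset[0,1]$ has positive measure, then $\sup_{[0,1]}|p|\le(4/|S|)^d\sup_S|p|$.
\end{lemma}

\begin{lemma}[Moser \cite{Mo}]\label{LmMoser}
Two smooth positive densities of equal mass on a closed connected manifold are related by a smooth diffeomorphism.
\end{lemma}

\subsection{A staircase}
Let $E_k\in[1-1/q_k,1]$, $k\ge1$, be numbers to be chosen in Section \ref{SecHyp}. Let $I_k$ be independent random variables that take each of the values $2,\dots,q_k$ with probability $E_k/q_k$, and the value $1$ otherwise. Set
\[
X_k=\frac{\delta_k}{2q_k}(I_k-\E I_k),\qquad X=\sum_{k\ge1}X_k,\qquad \Psi(x)=\E\,(x-X)_+ .
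\]
Let $\cK$ be the support of the law of $X$. A \emph{$k$-corner} is one of the $Q_k$ values of $X_1+\dots+X_k$; the only $0$-corner is $0$. The corresponding \emph{$k$-cluster} is the convex hull of the support of $X$ given this value. It lies within $\delta_{k+1}$ of its corner. Distinct $k$-clusters are at distance at least $\delta_k/(4q_k)$.

A \emph{gap} is a component of $\R\setminus\cK$. Its \emph{generation} is the least $k$ for which it is not contained in a $k$-cluster. The two unbounded gaps have generation $0$. For $k\ge1$ there are fewer than $Q_k$ gaps of generation $k$, each shorter than $\delta_k$. We label gaps by their generation and their order on the line, so that the labels do not depend on $(E_k)$.

The \emph{$k$-reduction} $[x]_k$ of a point $x$ is a gap of generation at most $k$. If $x$ lies in a $k$-cluster, it is the gap that adjoins this cluster on the right. Otherwise it is the gap containing $x$. Reductions of gaps are defined in the same way, and $[[x]_j]_k=[x]_{\min(j,k)}$.

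\begin{lemma}\label{LmStair}
The function $\Psi$ is convex, is affine on each gap, and equals $x_+$ outside the $0$-cluster. Moreover:
\begin{enumerate}
\item[(a)] $\Psi\in C^{1+\alpha}$ with $\alpha=1/(800\Omega)$.
\item[(b)] The slope of $\Psi$ on a gap of generation $k\ge1$ depends only on $E_1,\dots,E_k$. It is an affine function of $E_k$, whose value at $E_k=0$ is the slope on the $(k-1)$-reduction of the gap.
\item[(c)] The affine function that agrees with $\Psi$ on $[x]_k$ differs from $\Psi$ at $x$ by at most $2\delta_{k+1}$.
\item[(d)] For $\eps\le1$, the $\eps$-neighborhood of $\cK$ has measure at most $4\sqrt\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Psi'(x)=\Prob(X\le x)$ and $\E X=0$. This gives the first sentence and (b). Each $k$-cluster has probability at most $2^k/Q_k\le Q_k^{-1/2}$. An interval of length $d$, where $\delta_{k+1}/(4q_{k+1})\le d<\delta_k/(4q_k)$, meets at most one $k$-cluster, and $d\ge Q_k^{-400\Omega}$. This proves (a). If $x$ lies in a $k$-cluster, the two functions in (c) have slopes in $[0,1]$ and agree at its right end; otherwise they agree at $x$. Finally, if $\delta_{k+1}\le\eps\le\delta_k$, the measure in (d) is at most $4Q_k\eps\le4\sqrt\eps$.
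\end{proof}

\subsection{Creases}
An area preserving homeomorphism of the plane that is affine on both sides of a line has the form $z\mapsto\mathsf a(z+\ell(z)_+e)$. Here $\mathsf a$ is an area preserving affine map, $\ell$ is a nonconstant affine function, and $d\ell(e)=0$. To \emph{round} it is to replace it by
\begin{equation}\label{EqCrease}
G(z)=\mathsf a\big(z+\Psi(\ell(z))\,e\big).
\end{equation}
We call $G$ a \emph{crease}, $\{\ell=0\}$ its \emph{ridge}, and the preimage under $\ell$ of the $0$-cluster its \emph{strip}. A crease is an area preserving $C^{1+\alpha}$ diffeomorphism, and its inverse is a crease. Rounding changes nothing outside the strip. We allow $e=0$; the function $\ell$ is always part of the data.

\section{Construction of the maps}\label{SecCon}

\subsection{Charts.}
Take a simplicial triangulation of $M$ and give each triangle its affine structure and unit area. For a vertex $v$, let $\phi_v^0$ map the star of $v$ onto a regular polygon, affinely and preserving area on each triangle. Let $\mathsf b_v$ be the barycentric coordinate of $v$. The sets $U_v=\{\mathsf b_v>1/4\}$ cover $M$. If $U_v$ meets $U_{v'}$, then $vv'$ is an edge, and the transition map is affine on both sides of this edge.

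\begin{lemma}\label{LmAtlas}
There are a smooth structure and a smooth area on the triangulated surface, and area preserving $C^{1+\alpha}$ charts $\phi_v\colon U_v\to\R^2$, such that $|\phi_v-\phi_v^0|\le C\delta_1$ and the transition maps of $(\phi_v)$ are roundings of those of $(\phi_v^0)$.
\end{lemma}

\begin{proof}
Define $\Psi^\infty$ like $\Psi$, using a smooth symmetric density on $[-3\delta_1,3\delta_1]$ with the same variance as $X$. Since $\int(\Psi-x_+)\,dx=\E X^2/2$, the function $\Psi-\Psi^\infty$ has a primitive $F$ supported in $[-3\delta_1,3\delta_1]$.

Order each edge $vv'$ and write the transition from $v$ to $v'$ as $\mathsf a(z+\ell(z)_+e)$. Put $\tilde U_v=\{\mathsf b_v>1/5\}$. Precompose $\phi^0_{v'}$ with the map given in the chart $\phi_v^0$ by
\[
z\mapsto z+\chi(z)\big(\Psi^\infty(\ell(z))-\ell(z)_+\big)e .
\]
Here $\chi$ is a cutoff supported inside the two triangles adjacent to $vv'$ and equal to $1$ near the closure of $\tilde U_v\cap\tilde U_{v'}$. For small $\delta_1$ this map is monotone on lines parallel to the edge, so it is a homeomorphism. It is supported within $C\delta_1$ of the edge and away from the vertices, so it does not affect the other overlaps. Doing this for all edges gives charts on the $\tilde U_v$ with the smooth area preserving transitions $\mathsf a(z+\Psi^\infty(\ell(z))e)$. They define the smooth structure and the area.

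Next take a cutoff $\chi'$ supported in $\tilde U_v\cap\tilde U_{v'}$ and equal to $1$ near the closure of $U_v\cap U_{v'}$. In the chart at $v$, a constant multiple of $\chi'\cdot(F\circ\ell)$ has Hamiltonian vector field $(\Psi-\Psi^\infty)(\ell)\,e$ near that closure. This field is $C^{1+\alpha}$, has size $O(\delta_1)$, and is again supported within $C\delta_1$ of the edge. Precompose the chart at $v'$ with its time one map. The transition on $U_v\cap U_{v'}$ becomes \eqref{EqCrease}.
\end{proof}

By the classification of surfaces and Lemma \ref{LmMoser}, it suffices to prove Theorem \ref{ThMain} for this smooth structure and this area, normalized to have mass one. We regard the transition from a chart to itself as a crease with $e=0$, whose ridge has a generic direction and lies outside the chart.

\subsection{Bands.}
A \emph{band} is the closed region between two concentric parallel squares in a chart $\phi^0_v$. We only use bands inside $\{\mathsf b_v>0.3\}$, and we take them so small that two bands that meet lie in both chart domains. The intermediate squares are the \emph{levels} of the band. We choose bands $R_1,\dots,R_m$, with indices modulo $m$, having the following properties.
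\begin{enumerate}
\item[(B1)] The indices split into three consecutive groups, and the interiors of the bands of each group cover $M$.
\item[(B2)] Some interior level of $R_j$ contains a segment $S_j$ that crosses $R_{j-1}$ from one side to the other, has its ends outside $R_{j-1}$, and misses the edges and the diagonals of both bands.
\item[(B3)] No corner of $\partial R_j$ lies on an edge. No side or diagonal of a band is parallel to an edge in its chart. For $i\ne j$, no affine piece of the transition between the charts of $R_i$ and $R_j$ makes a side or diagonal of $R_i$ parallel to a side or diagonal of $R_j$.
\end{enumerate}
To obtain them, list three times a finite cover by thin bands, each of which is crossed by some short segment missing the edges and its diagonals. Between consecutive members $R,R'$ of this cyclic list insert a chain of small squares. The first has a side containing the segment that crosses $R$. Each further square, and finally a level of $R'$, meets its predecessor transversally at a point off the edges and corners. Such a chain exists because $M$ is connected. Thickening the inserted squares slightly gives (B1) and (B2). These conditions are open, and small generic rigid motions give (B3).

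Let $\Pi_j^0(\sigma,\rho)$ be the point at arclength $\sigma$ along the level of $R_j$ with inradius $\rho$, measured from the middle of a fixed side. This covering map preserves area and is affine between the lines $\sigma=(2n+1)\rho$, which lie over the diagonals. Round it along each such line, with $\ell=\sigma-(2n+1)\rho$. Rounding respects the deck transformation $(\sigma,\rho)\mapsto(\sigma+8\rho,\rho)$. So we get an area preserving $C^{1+\alpha}$ covering $\Pi_j$ of a neighborhood of the band, which we place in $M$ by the chart $\phi_v$.

\subsection{Twists.}
Let $\mathsf p_j$ be the outer perimeter of $R_j$. Divide the range of $\rho$ into an even number of equal intervals, of length between $4\mathsf p_j/L$ and $5\mathsf p_j/L$. Take the continuous function that has slopes $L$ and $-L$ alternately on these intervals and vanishes elsewhere. Round each of its corners $\rho_i$ using $\ell=\pm(\rho-\rho_i)$, where at the two extreme corners the sign makes $\ell$ positive inside the band. Call the result $\psi_j$, and note that $|\psi_j|\le C$.

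Fix a vector $(\omega_1,\dots,\omega_m)$ so small that (B1)--(B3) persist when the boundary levels of each $R_j$ move by up to $2|\omega_j|$. Lemma \ref{LmZero} will impose a genericity condition on it. For $a\in[0,1]$ define, in the coordinates $\Pi_j$,
\[
T_j(\sigma,\rho)=\big(\sigma+\psi_j(\rho-a\omega_j),\,\rho\big),\qquad\text{and put}\qquad f_a=T_m\circ\dots\circ T_1 .
\]
Each $T_j$ extends by the identity to an element of $\Diff_{\vol}^{1+\alpha}(M)$ that depends $C^1$ continuously on $a$. Scaling $\psi_j$ gives an isotopy to the identity. Near each corner of $\psi_j$, the map $T_j$ is a crease. The open regions between consecutive strips of these creases are the \emph{teeth}. From now on, $R_j$ denotes the union of the strips and teeth of $T_j$.

\subsection{Words.}\label{SSWords}
We apply $T_1,T_2,\dots$ periodically and call the application of $T_n$ the $n$th \emph{tick}. A tick is \emph{active} for an orbit if the point lies in $R_n$ at that moment. Inactive ticks do not move the point, so by (B1) every group contains an active tick. Hence active ticks are at most $m$ apart, and any three consecutive active ticks belong to three different bands.

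Suppose that a point, recorded in the $(\sigma,\rho)$-plane of $R_i$, has just undergone an active twist, and that the next active band is $R_j$. Its passage through the next active twist is a composition of four creases: an \emph{exit}, which is a local form of $\Pi_i$; a \emph{transition} between charts; an \emph{entry}, which is a local inverse of $\Pi_j$; and a \emph{twist}, which is a local form of $T_j$. We make the choice unique as follows. A point in a strip uses the crease of that strip. Each region between strips is assigned once and for all to an adjacent crease. For entries we fix one lift of each of the four half diagonals. Each crease is labelled by the bands involved.

An orbit thus becomes a sequence $z_{t+1}=G_t(z_t)$ in a disc of radius $C$. We call $t$ the \emph{time} and put $x_t=\ell_t(z_t)$. There are at most $CL$ twists and $C$ other creases. If translation parts are forgotten, only $C$ creases remain.

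A \emph{letter} is a crease together with a gap. For the two extreme creases of a twist we exclude the left unbounded gap, which lies outside the band. A letter defines an affine map, obtained by replacing $\Psi$ in \eqref{EqCrease} by its affine piece on the gap. A \emph{word} is a finite sequence of letters that follows the pattern above, with any three consecutive bands distinct. It may begin and end with any of the four kinds of letter. A \emph{block} consists of four letters, from an exit to a twist. A \emph{linear word} is a word whose translation parts have been forgotten.

Generations and reductions of letters are those of their gaps. The generation of a word is the largest generation of its letters. The \emph{$k$-reduced itinerary} of an orbit is the sequence $(G_t,[x_t]_k)$. As long as $x_t\notin\cK$, the orbit also has an unreduced itinerary.

\begin{remark}\label{RmTorus}
For Theorem \ref{ThFlow} we use different bands. On the flat torus take nine closed geodesics with distinct directions, in three groups of three, with no point common to a group. Let $R_j$ be the complement of a thin neighborhood of the $j$th geodesic. All charts are the universal cover, and $\Pi_j$ is a local isometry. The middle level of $R_j$ contains a segment $S_j$ crossing $R_{j-1}$. Cut the cylinder $R_j$ along a transversal segment that misses $S_j$. Exits, transitions and entries are now isometries, regarded as creases with $e=0$. An entry includes the integer translation to a fixed lift of the cut cylinder, and its ridge is the cut. The ridges of exits and transitions are placed so far away that they are never met. All these ridges are given generic directions, which takes the place of (B3). The twists are defined as before, and everything below applies to this model as well.
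\end{remark}

\begin{lemma}\label{LmCode}
Consider points recorded just after the same active twist.
\begin{enumerate}
\item[(a)] On any segment, the points whose next three letters, or next four letters, are prescribed form at most $C$ subsegments.
\item[(b)] If $z$ and $z'$ have different next blocks, then for one of them one of the next four values $x_t$ lies within $C_*|z-z'|$ of $\cK$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Prescribing the letters successively imposes convex conditions, apart from the conditions of lying, or not lying, in certain bands $R_l$. Once the exit letter is fixed, we have a straight segment in a chart. In the chart of $R_l$ it is straight except near an edge, where it is a convex arc. The boundary of $R_l$ is straight except near its corners, where it consists of convex arcs. By (B3) the curved parts do not meet. A line meets a convex arc in at most two components, and (a) follows. In the model of Remark \ref{RmTorus} all boundaries are straight.

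(b) We may assume that $|z-z'|$ is much smaller than the width of the strips. Suppose first that the next active bands differ. Then one of the points lies in its next active band and the other does not lie in that band. So the former is in an extreme strip of the twist, with $x_t$ within $C|z-z'|$ of $\min\cK$. If the bands agree, look at the first letters that differ. The two images are $C|z-z'|$ close and are separated by a line $\{\ell=x\}$, $x\in\cK$, belonging to some crease. One of them lies in the strip of this crease, and is therefore coded by it.
\end{proof}

\section{Hyperbolicity of sparse words}\label{SecHyp}

\subsection{Main result.}
Let $|w|$ be the length of a word, and let $H(w)$ be the sum over its letters of $h_g$, where $g$ is the generation of the letter.

\begin{definition}
A word $w$ is \emph{sparse} if, for every $k\ge1$ and every subword $w'$ of $[w]_k$,
\[
H(w')\le |w'|/50+13h_k .
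\]
\end{definition}

Sparseness passes to subwords and reductions. It is also preserved when one letter of the top generation $k$ is replaced by its $(k-1)$-reduction. There are at most $CQ_j$ linear letters of generation $j$, so the sum of $2^{-2H}$ over all linear words of length $n$ is at most $C^n$. Hence, with $C$ depending only on the geometry,
\begin{equation}\label{EqCount}
\sum 2^{H(w)}\le C^nQ_k^{39},
\end{equation}
where the sum is over sparse linear words of length $n$ and generation at most $k$.

Let $w=w_s\cdots w_t$ with $s<t$. Let $J_i$ be the derivative of the affine map of $w_i$, so that $|\det J_i|=1$. Put $\xi_i=d\ell_i/|d\ell_i|$, and let $u_i$ be a unit vector in $\ker\xi_i$. For $s\le r\le t$ set
\[
u_s^r=J_{r-1}\cdots J_su_s,\qquad \xi_t^r=\xi_tJ_{t-1}\cdots J_r,\qquad D_{s,t}=D(w)=\xi_t^r(u_s^r).
\]
We will often use that $|u_s^r|\ge|D_{s,r}|$ and $|\xi_t^r|\ge|D_{r,t}|$. For $r>s$ none of these quantities depends on the gaps of $w_s$ and $w_t$. The other letters are called \emph{interior}. The \emph{$k$-truncation at $r$} is the subword on $[s,t]\cap[r-h_k,r+h_k]$.

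If $D_{s,t}\neq0$, then the affine maps of $w$ have exactly one orbit with prescribed values of $x_s$ and $x_t$. Keeping these values fixed, put $\beta_r(w)=\partial x_r/\partial a$. Let $\eta_i=\omega_j\partial_\rho$ if $w_i$ is a twist of $R_j$, and $\eta_i=0$ otherwise. The parameter acts on $w_i$ by conjugation with the translation by $a\eta_i$. So $y_i=\partial_az_i-\eta_i$ satisfies
\begin{equation}\label{EqBeta}
y_{i+1}=J_iy_i+\eta_i-\eta_{i+1},\qquad \xi_s(y_s)=\xi_t(y_t)=0,\qquad \beta_r(w)=d\ell_r(y_r).
\end{equation}
In particular $x_r$ is affine in $a$, and $\beta_r$ depends only on the linear word.

\begin{proposition}\label{PrHyp}
There are a choice of $(E_k)$ and a number $\lambda=cL^{1/4}$ such that the following hold for every $k\ge1$, every sparse word $w_s\cdots w_t$ of generation at most $k$, and every $r\in[s,t]$.
\begin{enumerate}
\item[(a)] $|D_{s,t}|\ge\theta_k^{27}\lambda^{t-s}$.
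\item[(b)] $|D_{s,t}|\ge\theta_k|u_s^r|\,|\xi_t^r|$.
\item[(c)] Passing to the $k$-truncation at $r$ changes the directions of $u_s^r$ and $\xi_t^r$ by at most $\theta_k^2$.
\item[(d)] If $y_{i+1}=J_iy_i+g_i$ for $s\le i<t$, then
\[
|y_r|\le\theta_k^{-30}\Big(\max_i|g_i|+\lambda^{s-r}|\xi_s(y_s)|+\lambda^{r-t}|\xi_t(y_t)|\Big).
\]
\item[(e)] If $r-s\ge5$ and $t-r\ge5$, then $|\beta_r(w)|\ge\theta_k$.
\end{enumerate}
\end{proposition}

\subsection{Words of generation zero.}
Put $\Lambda=L^{1/4}$. Every fourth letter is a twist, so all words satisfy
\begin{equation}\label{EqUpper}
\|J_{t-1}\cdots J_s\|\le L(C_0\Lambda)^{t-s},
\end{equation}
where $C_0$ depends only on the geometry. We enlarge $C_0$ in the next lemma.

\begin{lemma}\label{LmZero}
Suppose that $(\omega_j)$ avoids a certain finite union of hyperplanes, independent of $L$. Then every word of generation zero satisfies:
\begin{enumerate}
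\item[(a)] $|d\sigma(u_s^r)|\le C|d\rho(u_s^r)|$ whenever $r>s$ and $w_r$ is a twist;
\item[(b)] $|D_{s,t}|\ge L^{-1}(\Lambda/C_0)^{t-s}$;
\item[(c)] $|\beta_r(w)|\ge L^{-2}$ whenever $r-s\ge5$ and $t-r\ge5$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the charts, the ridges of twists are sides of bands, those of exits and entries are diagonals, and those of transitions are edges or generic lines. By (B3), $D_{s,t}\neq0$ for every word of generation zero with no interior twist. These numbers form a finite set independent of $L$. This gives (a) at the first twist after $s$. A twist of generation zero is a shear of size $\pm L$. It stretches a vector satisfying (a) by at least $cL$ and brings it within angle $2/L$ of $\partial_\sigma$. The image is therefore uniformly transverse to each of the next four ridges. Induction gives (a). It also gives (b), since there are at least $(t-s)/4-1$ interior twists.

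For (c), number the interior twists $1,\dots,N$, and let $j_n$ be their bands. Write $\partial_az=(\dot\sigma_n,\dot\rho_n)$ before the $n$th of them and $(\dot\sigma'_n,\dot\rho_n)$ after it. Then
\[
\dot\sigma'_n-\dot\sigma_n=\pm L(\dot\rho_n-\omega_{j_n}).
\]
By transversality, $(\dot\rho_n,\dot\rho_{n+1})$ are linear coordinates for $\partial_a z$ between two twists. So for $1<n<N$,
\begin{equation}\label{EqThree}
\pm L(\dot\rho_n-\omega_{j_n})=c_-\dot\rho_{n-1}+c_0\dot\rho_n+c_+\dot\rho_{n+1},
\end{equation}
where $c_\pm\ne0$ and the coefficients lie in a finite set independent of $L$. The boundary conditions and transversality give $|\dot\sigma_1|\le C(1+|\dot\rho_1|)$ and $|\dot\sigma'_N|\le C(1+|\dot\rho_N|)$. Thus $L|\dot\rho_n-\omega_{j_n}|\le C(1+\max_i|\dot\rho_i|)$ for all $n$, and so $\dot\rho_n=\omega_{j_n}+O(1/L)$.

If $w_r$ is not a twist, it lies between two interior twists, and $\beta_r$ is within $O(1/L)$ of a nontrivial linear combination of $\omega_{j_n}$ and $\omega_{j_{n+1}}$. If $w_r$ is the $n$th twist, then $1<n<N$ and $\beta_r=\pm(\dot\rho_n-\omega_{j_n})$. By \eqref{EqThree}, $L\beta_r$ is within $O(1/L)$ of a nontrivial combination of $\omega_{j_{n-1}},\omega_{j_n},\omega_{j_{n+1}}$. The three indices are distinct, so it suffices that finitely many nonzero linear forms do not vanish at $(\omega_j)$.
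\end{proof}

\subsection{Proof of Proposition \ref{PrHyp}.}
Put $\lambda=2^{-\Gamma}\Lambda/C_0$ and take $L$ so large that $\lambda\ge2^{100\Gamma}$. Then $\lambda^{-h_k}\le\theta_k^{100}$. In place of (a) we prove
\begin{equation}\label{EqA}
|D_{s,t}|\ge L^{-1}(\Lambda/C_0)^{t-s}\,2^{-2\Gamma H(w)},
\end{equation}
which implies (a) by sparseness. We argue by induction on $k$. For generation zero, \eqref{EqA} is Lemma \ref{LmZero}(b). Suppose that $E_1,\dots,E_{k-1}$ have been chosen.
\vskip2mm

{\bf Step 1.} We choose $E_k$ so that (b) and (e) hold, with $2\theta_k$ in place of $\theta_k$, whenever $t-s\le2h_k$.

In this step $C$ depends only on the geometry. A sparse word of this length has at most $13$ letters of generation $k$. Let $y^0$ solve the recursion in \eqref{EqBeta} with $y_s^0=0$. Then
\[
D\beta_r=D\,d\ell_r(y_r^0)-d\ell_r(u_s^r)\,\xi_t(y_t^0).
\]
By Lemma \ref{LmStair}(b), $D$ and $D\beta_r$ are polynomials in $E_k$ of degree at most $26$. Their values at $E_k=0$ are the corresponding quantities for $\bar w=[w]_{k-1}$. By \eqref{EqCount} there are at most $Q_k^C$ such polynomials $p$. By Lemma \ref{LmRemez}, $|p(E)|<\eps|p(0)|$ on a subset of $[0,1]$ of measure at most $4\eps^{1/26}$. So there is $E_k\in[1-1/q_k,1]$ with $|p(E_k)|\ge Q_k^{-C}|p(0)|$ for all of them.

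We have $H(\bar w)\le3h_k/50+13h_k/200=h_k/8$. By \eqref{EqA},
\[
|D(\bar w)|\ge L^{-1}(\Lambda/C_0)^{t-s}\theta_k^{1/4}.
\]
Comparing with \eqref{EqUpper}, and using $C_0^{2(t-s)}\le Q_k^C$, we get
\[
\frac{|D(w)|}{|u_s^r||\xi_t^r|}\ge L^{-3}Q_k^{-C}\theta_k^{1/4},\qquad
|\beta_r(w)|\ge L^{-2}Q_k^{-C}\theta_k^{1/4}|\beta_r(\bar w)| .
\]
Under the hypothesis of (e), $|\beta_r(\bar w)|\ge\min(L^{-2},\theta_k^{1/200})$, by Lemma \ref{LmZero} or by induction. It remains to fix $\Gamma\ge2C$ and take $h_1$ large.
\vskip2mm

{\bf Step 2.} We prove (c), (b) and \eqref{EqA}, in this order, by induction on $t-s$.

Suppose that $s'=r-h_k>s$. Since area is preserved, the angle between $u_s^r$ and $u_{s'}^r$ is at most $|u_s^{s'}|/(|u_s^r||u_{s'}^r|)$. Applying (b) to the shorter word on $[s,r-1]$ gives
\[
C_L|u_s^r|\ge|D_{s,r-1}|\ge\theta_k|u_s^{s'}|\,|D_{s',r-1}| .
\]
Also $|u_{s'}^r|\ge|D_{s',r}|$. By (a) for shorter words, the angle is at most $C_L\theta_k^{-55}\lambda^{-2h_k}\le\theta_k^2$. The argument for $\xi_t^r$ is symmetric and uses the word on $[r+1,t]$. This proves (c).

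Statement (b) says that the angle between $u_s^r$ and $\ker\xi_t^r$ is at least $\theta_k$. By Step 1 and (c), it is at least $2\theta_k-2\theta_k^2$.

For \eqref{EqA} we use a further induction on the number of interior letters of generation $k$. If there are none, then $D(w)=D([w]_{k-1})$. Otherwise let $w'$ be obtained by reducing one of them, say $w_r$. By (b),
\[
|D(w')|\le C_L|u_s^r||\xi_t^r|\le C_L\theta_k^{-1}|D(w)| .
\]
Since $H(w')\le H(w)-0.99h_k$, the bound for $w'$ implies the bound for $w$.
\vskip2mm

{\bf Step 3.} We prove (d) and (e).

By (a) and (b), for $s\le r\le r'\le t$,
\begin{equation}\label{EqDich}
|u_s^{r'}|\ge\theta_k^{28}\lambda^{r'-r}|u_s^r|,\qquad|\xi_t^r|\ge\theta_k^{28}\lambda^{r'-r}|\xi_t^{r'}| .
\end{equation}
Let $v^i$ solve $v^{i+1}=J_iv^i$ with $v^t=u_t$. Then $|v^i|=|\xi_t^i|$ and $|\det(u_s^i,v^i)|=|\xi_s(v^s)|=|D_{s,t}|$. The boundary data in (d) therefore contribute $\xi_t(y_t)u_s^r/D_{s,t}$ and $\pm\xi_s(y_s)v^r/D_{s,t}$ to $y_r$. By (b) and (a), these terms have norms at most $\theta_k^{-28}\lambda^{r-t}|\xi_t(y_t)|$ and $\theta_k^{-28}\lambda^{s-r}|\xi_s(y_s)|$. Next write $g_i=c'u_s^{i+1}+c''v^{i+1}$. Its contribution to $y_r$ is $-c'u_s^r$ if $r\le i$, and $c''v^r$ if $r>i$. By (b) and \eqref{EqDich}, this has norm at most $\theta_k^{-29}\lambda^{-|r-i-1|}|g_i|$. Summing gives (d).

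By (d), the solution of \eqref{EqBeta} is bounded by $C\theta_k^{-30}$. Apply (d) to its difference with the solution for the $k$-truncation at $r$. We find that truncation changes $\beta_r$ by at most $C\theta_k^{-60}\lambda^{-h_k}\le\theta_k$. Now (e) follows from Step 1. \qed

\section{Deriving quenched sparseness from an annealed estimate}\label{SecSparse}

The staircase is now fixed. In this section $\Prob$ and $\E$ refer to $a$, distributed uniformly in $[0,1)$.

\begin{proposition}\label{PrSparse}
With probability at least $1-2\delta_1^{1/7}$, every finite part of every reduced itinerary of every orbit is sparse.
\end{proposition}

The idea is that two visits to the $k$-clusters nearly determine the orbit between them. A third visit in between is then a condition on $a$.

\begin{proof}
Let $a_k=\delta_k\lfloor a/\delta_k\rfloor$. These dyadic grids are nested. We define sets $\cW_k$ of words of generation at most $k$, closed under taking subwords and depending only on $a_k$. Put
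\[
\zeta(w)=2^{P(H(w)-|w|/50)},\qquad Z_k=\sum_{w\in\cW_k}\zeta(w),
\]
where the empty word is included. Let $\cW_0$ consist of all words of generation zero. There are at most $CL$ letters of generation zero, so $Z_0\le2$ for large $P$. We continue the construction as long as
\begin{equation}\label{EqZ}
Z_j\le Q_j^{13P}\qquad\text{for }1\le j\le k .
\end{equation}
The $j$-reduction of a word of $\cW_k$ will lie in $\cW_j$. Bounding a single term of $Z_j$ by the sum then shows that, under \eqref{EqZ}, all words of $\cW_k$ are sparse. Note also that $Z_k\le Q_{k+1}^{P/15}$.
\vskip2mm

{\bf Step 1.} Definition of $\cW_{k+1}$.

Let $v,v'\in\cW_k$ have length at least $5$. Call the pair \emph{resonant} if there are a letter $o$ with $vv'o\in\cW_k$ and $k$-corners $\mathsf c,\mathsf c',\mathsf c''$ with the following property. For the parameter $a_{k+1}$, take the affine orbit of $vv'o$ that has $x=\mathsf c$ at the first letter and $x=\mathsf c''$ at the last. Then $|x-\mathsf c'|\le\delta_{k+1}^{1/2}$ at the first letter of $v'$.

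Let $\cW_{k+1}$ consist of the words $w$ of generation at most $k+1$ that satisfy two conditions. First, $[w]_k\in\cW_k$. Second, whenever $w_s,w_r,w_t$ have generation $k+1$, with $r-s\ge5$ and $t-r\ge5$, the subwords of $[w]_k$ on $[s,r)$ and $[r,t)$ form a resonant pair.
\vskip2mm

{\bf Step 2.} Every finite part of a $k$-reduced itinerary belongs to $\cW_k$.

This is clear for $k=0$. Assume it for $k$, and suppose that the $(k+1)$-reduced itinerary of an orbit has letters of generation $k+1$ at times $s,r,t$ as above. Then $x_s,x_r,x_t$ lie within $\delta_{k+1}$ of $k$-corners $\mathsf c,\mathsf c',\mathsf c''$. Compare the true orbit with the affine orbit of its $k$-reduced itinerary that has parameter $a_{k+1}$ and end values $\mathsf c,\mathsf c''$. By Lemma \ref{LmStair}(c), the difference solves the problem in Proposition \ref{PrHyp}(d) with all data at most $C_L\delta_{k+1}$. So it is at most $C_L\theta_{k+1}^{-30}\delta_{k+1}$, which is much less than $\delta_{k+1}^{1/2}$. The pair is therefore resonant.
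\vskip2mm

{\bf Step 3.} The annealed estimate.

Condition on a value of $a_k$ for which \eqref{EqZ} holds. Then $\cW_k$ is fixed, and $a_{k+1}$ is uniform on a grid of mesh $\delta_{k+1}$ in an interval of length $\delta_k$. For a given pair $(v,v')$ there are at most $C_LQ_k^4$ choices of $o,\mathsf c,\mathsf c',\mathsf c''$. For each of them, the value of $x$ at the first letter of $v'$ is affine in $a_{k+1}$. By Proposition \ref{PrHyp}(e), its slope is at least $\theta_{k+1}$ in absolute value. Hence
\[
\Prob\big((v,v')\text{ is resonant}\mid a_k\big)\le C_LQ_k^4\,\frac{\delta_{k+1}^{1/2}}{\theta_{k+1}\delta_k}\le\delta_{k+1}^{1/3}.
\]
Define a matrix indexed by $\cW_k$ by $\cM(v,v')=\sqrt{\zeta(v)\zeta(v')}$ for resonant pairs, and $\cM(v,v')=0$ otherwise. Then
\[
\E\big(\|\cM\|_{\rm HS}^2\mid a_k\big)\le Z_k^2\,\delta_{k+1}^{1/3}.
\]
By Markov's inequality, outside an event of conditional probability $Z_k^2\delta_{k+1}^{1/6}\le\delta_{k+1}^{1/7}$, the norm of $\cM$ on $\ell^2(\cW_k)$ satisfies
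\begin{equation}\label{EqHS}
\|\cM\|\le\|\cM\|_{\rm HS}\le\delta_{k+1}^{1/12}.
\end{equation}

{\bf Step 4.} The bound \eqref{EqHS} implies \eqref{EqZ} for $k+1$.

Given $w\in\cW_{k+1}$, let $t_1$ be the first position of a letter of generation $k+1$. Let $t_{i+1}$ be the first such position with $t_{i+1}\ge t_i+5$. Cutting just before each of $t_1,\dots,t_n$ gives $[w]_k=v_0v_1\cdots v_n$, and $(v_i,v_{i+1})$ is resonant for $1\le i\le n-2$. Every letter of generation $k+1$ occupies one of the first five positions of some $v_i$ with $i\ge1$. So the words $w$ that give the same $(v_0,\dots,v_n)$ have total weight at most $Y^n\prod_i\zeta(v_i)$, where
\[
Y=\big(1+Q_{k+1}^{P+1}\big)^5\le Q_{k+1}^{6P}.
\]
For $n\ge2$, the sum of $\zeta(v_1)\cdots\zeta(v_{n-1})$ over resonant chains equals
\[
\big\langle\sqrt\zeta,\ \cM^{n-2}\sqrt\zeta\,\big\rangle\le Z_k\|\cM\|^{n-2}.
\]
For large $\Omega$ we have $Y\|\cM\|\le1/2$. Therefore
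\[
Z_{k+1}\le Z_k+YZ_k^2+Z_k^3\sum_{n\ge2}Y^n\|\cM\|^{n-2}\le4Y^2Z_k^3\le Q_{k+1}^{13P}.
\]

Thus \eqref{EqZ} holds for all $k$ outside an event of probability $\sum_{k\ge1}\delta_k^{1/7}\le2\delta_1^{1/7}$. Step 2 completes the proof.
\end{proof}

For the rest of the paper we fix a parameter $a$ for which the conclusion of Proposition \ref{PrSparse} holds.

\section{Evolution of segments}\label{SecSeg}

\subsection{Standard segments.}
Start with a segment of a line $\{\rho={\rm const}\}$ just after an active twist, for which the value of $x$ at that twist is not in $\cK$. Follow it for finitely many blocks, possibly none, and suppose that all of its points have the same letters. The image $W$ is called a \emph{standard segment}. Its length satisfies $|W|\le C$, and its subsegments are standard. We write $\fm_W$ for normalized length on $W$.

We place $W$ at time $0$. Its \emph{past} is the word $w_s\cdots w_{-1}$ that begins with the initial twist, so $W$ has direction $u_s^0$. The constants in Proposition \ref{PrHyp} depend on the largest generation in the whole word. Our first task is to show that distant letters do not matter.

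Call a time $r$ \emph{$k$-regular} for a word if, for every $j>k$, no interior letter of generation $j$ lies within distance $h_j$ of $r$.

\begin{lemma}\label{LmReg}
Let $w_s\cdots w_t$ be sparse, and let $r\in(s,t]$ be $k$-regular, where $k\ge0$. Then the interior letters of the $(k+1)$-truncation at $r$ have generation at most $k$. Passing to this truncation changes the directions of $u_s^r$ and $\xi_t^r$ by at most $2\theta_{k+1}^2$. If $k\ge1$, then $|D_{s,t}|\ge\frac12\theta_k|u_s^r||\xi_t^r|$.
\end{lemma}

\begin{proof}
For $j\ge k$, the interior letters of the $(j+1)$-truncation have generation at most $j$. Its end letters may be reduced without effect. For $j>k$, Proposition \ref{PrHyp}(c) shows that passing from it to the $j$-truncation changes the directions by at most $\theta_j^2$. For large $j$ the truncation is the whole word. Sum over $j>k$ and apply Proposition \ref{PrHyp}(b).
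\end{proof}

\begin{lemma}\label{LmExp}
Let $W$ be a standard segment.
\begin{enumerate}
\item[(a)] If $k\ge0$ and $|W|>\delta_{k+1}^{1/2}$, then for $j>k$ no letter $w_r$ of the past with $r>s$ and $r\ge-2h_j$ has generation $j$.
\item[(b)] Suppose that a point of $W$ has letters $w_0,\dots,w_{t-1}$ of generation at most $k$, where $k\ge1$. The affine function $x_t$ determined by these letters and the next crease has derivative along $W$ of size at least $|W|\,\theta_k^{29}\lambda^t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise take a counterexample $w_r$ with $j$ maximal. Since $h_{j'}+2h_j\le2h_{j'}$ for $j'>j$, the time $r$ is $j$-regular for $w_s\cdots w_r$. At time $r$ the segment thus makes an angle at least $\theta_j/2$ with the ridge, and $\ell_r$ maps it into a gap shorter than $\delta_j$. Its length is then at most $C\delta_j/\theta_j$. Hence $|W|\le C_L^{h_j}\delta_j/\theta_j\le\delta_j^{1/2}$, a contradiction.

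(b) Let $k'\ge k$ be minimal with $|W|>\delta_{k'+1}^{1/2}$. Either $k'=k$ or $\theta_{k'}\ge\delta_{k'}^{1/2}\ge|W|$. By (a), time $0$ is $k'$-regular for the word on $[s,t]$, whose last letter we reduce if necessary. So $W$ makes an angle at least $\frac12\min(\theta_k,|W|)$ with $\ker\xi_t^0$. Moreover $|\xi_t^0|\ge\theta_k^{27}\lambda^t$ by Proposition \ref{PrHyp}(a).
\end{proof}

A standard segment is \emph{full} if its projection to the $\rho$-axis is that of an entire tooth. Its length is then at least $c/L>\delta_1^{1/2}$. By Lemmas \ref{LmExp}(a), \ref{LmReg} and \ref{LmZero}(a), it satisfied $|d\sigma|\le C|d\rho|$ before the last twist. Its $\sigma$-projection had length $O(1/L)$ then, and so has length at least $3.9\,\mathsf p_j$ now. In particular a full segment has length at least $c$, and it winds three times around its band within distance $C/L$ of one level.

\subsection{Growth.}

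\begin{lemma}\label{LmGrowth}
Up to a null set, every standard segment $W$ splits into subsegments, each of which is mapped affinely onto a full segment after some number $\tau\ge1$ of ticks, and
\[
\fm_W(\tau>n)\le C_*|W|^{-2}e^{-c_*n}.
\]
Consequently, the part of $W$ where $\tau>n$ has length at most $C_*e^{-c_*n/2}$.
\end{lemma}

\begin{proof}
Proceed block by block. Subdivide each current segment according to its next three letters. Whenever one of the resulting segments crosses a whole tooth, stop the part in this tooth: it is full after the twist. Subdivide the rest according to the twist letter, and continue.

A segment about to be twisted leaves at most two unstopped pieces with a twist letter of generation zero. It leaves at most $CL\le2^{h_1}$ pieces with a given linear twist letter of positive generation. By Lemma \ref{LmCode}(a), after $n$ blocks there are at most $C^n2^{H(w)}$ unstopped segments with a given linear word $w$. By \eqref{EqCount}, at most $C^nQ_k^{39}$ of them have a word of generation at most $k$.

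Let $n\ge h_1$, and choose $k$ with $h_k\le n<h_{k+1}$. The function $x_{4n-1}$ is bounded and $\lambda^4=cL$. By Lemma \ref{LmExp}(b), the unstopped segments just counted have total $\fm_W$-measure at most
\[
C_L|W|^{-2}Q_k^{C}(C/L)^n\le C_L|W|^{-2}2^{-n},
\]
since $Q_k\le2^n$ and $L$ is large.

Any other unstopped point has a first time $t<4n$ at which $x_t$ lies in a $k$-cluster. These clusters have total length at most $2Q_k\delta_{k+1}$. If $4i\le t<4i+4$, there are at most $C_LC^iQ_k^{42}$ choices for the unstopped segment after $i$ blocks, the further letters before $t$, and the crease at $t$. By Lemma \ref{LmExp}(b) again, such points have measure at most
\[
C_L|W|^{-2}Q_k^C\delta_{k+1}\sum_{i\ge0}(C/L)^i\le|W|^{-2}\delta_{k+1}^{1/2}\le|W|^{-2}2^{-n}.
\]
A block takes at most $m$ ticks, so the first assertion follows. The second follows from $\min(x,K/x)\le\sqrt K$.
\end{proof}

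\subsection{Bringing segments together.}

\begin{lemma}\label{LmMeet}
Given $\eps_0>0$, there are $n_0$ and, for each tick $i$ modulo $m$, a full segment $W_i^*$ with the following property. If $n\ge n_0$, then every full segment at tick $i-n$ has a subsegment, of relative length at least $C_L^{-n}$, whose image at tick $i$ is full and has its endpoints within $\eps_0$ of those of $W_i^*$.
\end{lemma}

\begin{proof}
In each $R_j$ fix a tooth within distance $C/L$ of the segment $S_j$ from (B2). A full segment at tick $j-1$ winds around $R_{j-1}$, so it crosses this tooth near $S_j$. There the exit, transition and entry letters have generation zero. So it has a subsegment whose image at tick $j$ is a full segment in the chosen tooth.

Before the twist, all segments obtained in this way have $\sigma$ in a fixed interval of length at most $1.1\,\mathsf p_j$. After the twist, their $\sigma$-projections therefore share a fixed interval of length $2\mathsf p_j$. Fix one passage across $S_{j+1}$ in the middle part of that interval, and use it at the next tick. With these choices, all our segments follow the same periodic word of generation zero from their second block on.

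Corresponding endpoints of two final segments have the same value of $x$ at the last twist. By Proposition \ref{PrHyp}(d), they are $C_*\lambda^{-4n_0}$ close. So any one of the final segments may serve as $W_i^*$. The bound on the relative length follows from \eqref{EqUpper}.
\end{proof}

\subsection{Matching.}

\begin{lemma}\label{LmMatch}
There is $\eps_0>0$ with the following property. Let $W,W'$ be full segments at the same tick whose endpoints are $\eps_0$ close. Then for every $n\ge0$,
\[
\fm_W-\fm_{W'}=\mu_n-\mu'_n+\nu_0+\dots+\nu_n,
\]
where:
\begin{enumerate}
\item[(a)] $0\le\mu_n\le\fm_W$, and $\mu_n'$ is the image of $\mu_n$ under a map $\pi$ such that $z$ and $\pi z$ are $C_*e^{-c_*i}$ close after $i$ ticks, for every $i\le n$.
\item[(b)] Each $\nu_i$ is a signed combination of measures $\fm_V$, where each $V$ is mapped affinely onto a full segment. Let $b_\tau$ be the sum, over all $i$, of the absolute values of the coefficients for which this takes $\tau$ ticks. Then $\sum_\tau b_\tau\le1/4$ and $b_\tau\le C_*e^{-c_*\tau}$.
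\end{enumerate}
\end{lemma}

\begin{proof}
Call an initial part $w_0w_1\cdots$ of the itinerary of a point of $W$ or $W'$ \emph{tame} if every letter $w_i$ of generation $j\ge1$ has $i>2h_j$.
\vskip2mm

{\bf Step 1.} Estimates for tame words.

Given a time $r\ge0$, let $k\ge1$ be minimal with $h_{k+1}\ge r$. Then $Q_k\le2^rQ_1$. In a tame word, the letters up to time $r$ have generation at most $k$, and $r$ is $k$-regular. By \eqref{EqCount}, there are at most $C_*(CL)^n$ tame words of $n$ blocks. By Lemma \ref{LmExp}(b), $x_r$ has derivative at least $c_*(c\lambda)^r$ along $W$ or $W'$. By Lemma \ref{LmReg} and Proposition \ref{PrHyp}(a), for $0<r\le t$,
\begin{equation}\label{EqContr}
|\xi_t^0|\ge|D_{0,t}|\ge\tfrac12\theta_k|D_{0,r}||\xi_t^r|\ge c_*(c\lambda)^r|\xi_t^r| .
\end{equation}

For a tame word $w$ of $n$ blocks, let $\pi_w$ be the projection from the line of $W$ to the line of $W'$ along $\ker\xi^0_{4n-1}$. For $n=0$, project along $\partial_\rho$. By Lemma \ref{LmExp}(a), time $0$ is $1$-regular even when the past is included. So the kernel makes an angle at least $\theta_1/4$ with both lines. For small $\eps_0$, the map $\pi_w$ changes lengths by a factor between $1/2$ and $2$, and it moves points of $W$ by at most $C_*\eps_0$.

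During the first $r$ steps, the length of a vector in $\ker\xi_t^0$ is multiplied by $|\xi_t^r|/|\xi_t^0|$. By \eqref{EqContr}, if $z$ and $\pi_wz$ both follow $w$, then their distance at time $r\le4n$ is at most
\begin{equation}\label{EqClose}
C_*\eps_0(c\lambda)^{-r}.
\end{equation}
Let $w^+$ be a tame extension of $w$ by one block. Since area is preserved, the angle between the two kernels is at most $C_*/(|\xi^0_{4n-1}||\xi^0_{4n+3}|)$ for $n\geq 1$. Hence, on $W$ and for all $n\geq 0$,
\begin{equation}\label{EqProj}
|\pi_{w^+}-\pi_w|\le C_*\eps_0(cL)^{-2n}.
\end{equation}

{\bf Step 2.} Construction of the measures.

We define finite families $\cG_n$ of disjoint segments $V\subset W$ such that $V$ and $\pi_wV\subset W'$ follow the same tame word $w$ of $n$ blocks. Let $\cG_0=\{W\cap\pi_\emptyset^{-1}W'\}$. Given $V\in\cG_n$ and a tame extension $w^+$, consider the points $z\in V$ for which both $z$ and $\pi_wz$ follow $w^+$. By Lemma \ref{LmCode}(a) they form at most $C$ segments $U$. Put each $U\cap\pi_{w^+}^{-1}\pi_wU$ into $\cG_{n+1}$. Each word then has at most $C^n$ segments, so $\#\cG_n\le C_*(CL)^n$.

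Let $\mu_n$ be the restriction of $\fm_W$ to $\bigcup\cG_n$, and let $\mu'_n$ be its image under the maps $\pi_w$. Set
\[
\nu_0=(\fm_W-\mu_0)-(\fm_{W'}-\mu_0'),\qquad \nu_{n+1}=(\mu_n-\mu_{n+1})-(\mu'_n-\mu'_{n+1}).
\]
The required identity holds. After $i$ ticks, between $\lfloor i/m\rfloor$ and $i$ blocks have been completed, so (a) follows from \eqref{EqClose}.
\vskip2mm

{\bf Step 3.} The total variation of $\nu_n$.

Clearly $\|\nu_0\|\le C_*\eps_0$. There are three contributions to $\nu_{n+1}$.

First, the next block of $z$ or of $\pi_wz$ may be undefined or violate tameness. Let $t$ be the first time at which this happens, and let $k\ge0$ be minimal with $t\le2h_{k+1}$. Then $x_t$ lies in a $k$-cluster, and the earlier letters have generation at most $k$. By \eqref{EqCount}, there are at most $Q_{k+1}^{C_L}$ choices for the segment of $\cG_n$, the letters before $t$ and the crease at $t$. Lemma \ref{LmExp}(b), applied with $k+1$, bounds the measure of these points by
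\[
Q_{k+1}^{C_L}\delta_{k+1}\le\delta_{k+1}^{1/2}\le\delta_1^{1/4}2^{-t}.
\]

Second, the two extensions may be tame but different. By \eqref{EqClose} and Lemma \ref{LmCode}(b), one of the two points then has a value $x_t$, with $4n\le t<4n+4$, within $C_*\eps_0(cL)^{-n}$ of $\cK$. By Lemma \ref{LmStair}(d) and Step 1, these points have measure at most
\[
C_*(CL)^n\cdot\big(\eps_0(cL)^{-n}\big)^{1/2}\cdot(cL)^{-n}\le C_*\sqrt{\eps_0}\,2^{-n}.
\]

Third, each $U$ is shortened, and $\pi_w$ is replaced on it by $\pi_{w^+}$. Both maps are affine, so by \eqref{EqProj} this changes the measures by at most $C_*\eps_0(cL)^{-2n}$ for each $U$. The total is at most $C_*\eps_02^{-n}$.

Hence $\|\nu_n\|\le(C\delta_1^{1/4}+C_*\sqrt{\eps_0})2^{-n}$. The sum is at most $1/4$ if $h_1$ is large and then $\eps_0$ is small.
\vskip2mm

{\bf Step 4.} Proof of (b).

On $W$ and on $W'$, the measure $\nu_{n+1}$ has a bounded step density with at most $C_*(CL)^n$ steps. Each step follows one tame word of $n$ blocks. Its image is a standard segment, at least $c_*$ times as long as the step. Apply Lemma \ref{LmGrowth} to these images, and directly to the steps of $\nu_0$. This gives the representation in (b), with $\sum_\tau b_\tau\le1/4$ and
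\[
b_\tau\le C_*\sum_{n\ge0}\min\big(2^{-n},\,(CL)^ne^{-c_*(\tau-mn)}\big).
\]
The right side decays exponentially in $\tau$.
\end{proof}

\section{Exponential Mixing}\label{SecMix}

We can now prove the main theorems. The idea is that a definite part of any two full segments can be matched, while the remaining mass quickly becomes full again. This gives a renewal inequality for the oscillation of averages over full segments.

\begin{proof}[Proof of Theorem \ref{ThMain}]
Take $h_1$ so large that $2\delta_1^{1/7}\le\eps$; this does not affect $\alpha$. Let $f=f_a$ with $a$ as in Proposition \ref{PrSparse}. Let $B$ be a function of zero mean such that, for some $N$,
\begin{equation}\label{EqB}
|B|\le1,\qquad|B(z)-B(z')|\le\max_{0\le i\le N}d(f^iz,f^iz').
\end{equation}
No constant below depends on $B$ or $N$.

Let $W$ be a standard segment at tick $i$, and suppose that $m$ divides $i+n$. Write $B(W,n)$ for the $\fm_W$-average of $B$ evaluated $n$ ticks later, using the inverse maps if $n<0$. We call $n$ the remaining time. Let $B^+(n)$ and $B^-(n)$ be the supremum and infimum of $B(W,n')$ over full $W$ and $n'\ge n$. The difference $\Delta(n)=B^+(n)-B^-(n)$ is nonincreasing and at most $2$.
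\vskip2mm

{\bf Step 1.} We have $B^-(n)\le0\le B^+(n)$.

The first active tick is $j$ on the set $M_j=R_j\setminus\bigcup_{i<j}R_i$. On $R_j$ the area is a multiple of $d\sigma\,d\rho$. Given $\varrho>0$, cut the levels of $R_j$ into arcs of $\sigma$-length $\varrho$ and one shorter arc. Keep the arcs of length $\varrho$ that lie in $M_j$. The boundaries of the bands are $C^1$ curves, so the arcs kept for $j=1,\dots,m$ carry all of $\vol$ except for mass $C_*\varrho$. Almost every such arc becomes a standard segment $W$ of length $\varrho$ at tick $j$. By Lemma \ref{LmGrowth}, for $n'\ge n$,
\begin{equation}\label{EqShort}
\operatorname{dist}\big(B(W,n'),\,[B^-(n),B^+(n)]\big)\le C_*\varrho^{-2}e^{-c_*(n'-n)} .
\end{equation}
Integrate over the arcs and use the invariance of $\vol$. Letting $n'\to\infty$ and then $\varrho\to0$ proves the claim. In particular $|B(W,n)|\le\Delta(n)$ for full $W$.
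\vskip2mm

{\bf Step 2.} Take $\eps_0$ from Lemma \ref{LmMatch} and $n_0$ from Lemma \ref{LmMeet}. Given $n$, let $W^*$ be the reference segment at the tick with remaining time $n-n_0$. We claim that there is $\kappa\in(0,1/2]$ such that, for every full $W$ and every $n'\ge n$,
\begin{equation}\label{EqRenew}
B(W,n')=\kappa\,\E\,B(W^\sharp,n-n_0)+(1-\kappa)\,\E\,B(W^\flat,n-\tau).
\end{equation}
Here $W^\sharp$ is a random full segment whose endpoints are $\eps_0$ close to those of $W^*$, the random segment $W^\flat$ is full, and $\tau\ge1$ satisfies $\Prob(\tau>i)\le C_*e^{-c_*i}$.

Apply Lemma \ref{LmGrowth} repeatedly. This gives a random sequence of full segments with strictly decreasing remaining times. Full segments have length at least $c$, so the decrements have uniformly exponential conditional tails. Each integer is visited at most once. Hence the probability of jumping over $[n,n+S]$ is at most $\sum_{i>S}C_*e^{-c_*i}$, which is less than $1/2$ for a fixed large $S$.

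Stop when the remaining time is first at most $n+S$. If it is at least $n$, Lemma \ref{LmMeet} provides a subsegment of relative length at least $C_L^{-S-n_0}$ that becomes full and close to $W^*$ at remaining time $n-n_0$. Keep exactly the mass $\kappa=\frac12C_L^{-S-n_0}$ of these subsegments, by scaling their weights. Continue to apply Lemma \ref{LmGrowth} to all other mass until it is full with remaining time less than $n$. The at most two pieces left over from each selected segment are covered by the last assertion of that lemma. The same summation as before shows that the overshoot $\tau$ has a uniformly exponential tail. This proves \eqref{EqRenew}.
\vskip2mm

{\bf Step 3.} $\Delta(n)$ decays exponentially.

Let $n>n_0$. Use Lemma \ref{LmMatch} for $W^\sharp$ and $W^*$, with $n+mN$ in place of $n$. By \eqref{EqB} and Step 1,
\[
|B(W^\sharp,n-n_0)-B(W^*,n-n_0)|\le C_*e^{-c_*n}+\sum_i b_i\,\Delta(n-n_0-i).
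\]
Subtract two instances of \eqref{EqRenew}, with independent overshoots $\tau,\tau'$. The terms $B(W^*,n-n_0)$ cancel. If $\Delta(i)\le Ke^{-\gamma i}$ for all $i<n$, we obtain
\[
\Delta(n)\le C_*e^{-c_*n}+Ke^{-\gamma n}\sup\Big[(1-\kappa)\,\E e^{\gamma\max(\tau,\tau')}+2\kappa\sum_ib_ie^{\gamma(n_0+i)}\Big].
\]
The supremum is over the laws of $\tau,\tau'$ and the sequences $(b_i)$ that can occur. At $\gamma=0$ the bracket is at most $1-\kappa/2$. All tails are uniformly exponential, so it is at most $1-\kappa/4$ for some fixed $\gamma\in(0,c_*)$. Take $K$ larger than $4C_*/\kappa$ and $2e^{\gamma n_0}$. By induction, $\Delta(n)\le Ke^{-\gamma n}$ for all $n$.
\vskip2mm

{\bf Step 4.} Conclusion.

A Lipschitz function $A$ varies by at most $C_*\varrho\|A\|_{\rm Lip}$ on each arc of Step 1. By \eqref{EqShort} and Step 3,
\[
\left|\int A\,(B\circ f^n)\,d\vol\right|\le C_*\|A\|_{\rm Lip}\big(\varrho+\varrho^{-2}e^{-c_*n}\big).
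\]
With $\varrho=e^{-c_*n/3}$ the right side decays exponentially. Given Lipschitz functions $A_0,\dots,A_k$, take for $B$ the function $\prod_{i\ge1}A_i\circ f^{n_i-n_1}$, minus its mean, divided by $2k\prod_{i\ge1}\|A_i\|_{\rm Lip}$. It satisfies \eqref{EqB}. So the factor $A_0$ splits off with an error that is exponentially small in $n_1-n_0$. Induction on $k$ gives Definition \ref{DefEM} for Lipschitz functions. The H\"older case follows by mollifying each $A_i$ at a suitable exponentially small scale.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThFlow}]
Use the bands of Remark \ref{RmTorus}. Then $T_j$ is the time one map of the $C^{1+\alpha}$ shear field $\mathbf u_j=\psi_j(\rho-a\omega_j)\,\partial_\sigma$ on the flat torus. Let $\chi_j$ be a smooth $1$-periodic function of mean one, supported in $((j-1)/9,\,j/9)$ modulo $1$. Put $\mathbf u(t,\cdot)=\sum_j\chi_j(t)\mathbf u_j$. Its flow satisfies $\Phi_{n+t}=\Phi_t\circ f_a^n$, and the maps $\Phi_t$ with $0\le t\le1$ are uniformly Lipschitz. The theorem follows from the exponential mixing of $f_a$.
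\end{proof}

\end{document}
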